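\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Aa}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cond}{Cond}
\numberwithin{equation}{section}

\title{Contour lines of the mollified 2D Gaussian free field: height gap, SLE$_4$, and CLE$_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be the two-dimensional continuum Gaussian free field, and let $\Gamma_\eps$ be its convolution at scale $\eps$ with a smooth, non-negative, compactly supported kernel. We prove that contour lines of the smooth function $\Gamma_\eps$ converge to level lines of $\Gamma$, in probability and in the Hausdorff sense, whatever the kernel. With boundary values $\pm\lambda$, the zero contour converges to SLE$_4$. With zero boundary values, the outermost contours at heights $\pm\lambda$ converge to CLE$_4$.

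The main step is a height gap theorem: connections of $\Gamma$ above a level $c$ are followed by connections of $\Gamma_\eps$ above $c+\lambda$. We consider the best shift for which such a statement is true, and show that any local slack would improve it. The way in which two-valued sets touch the boundary then shows that this shift is at least $\lambda$.
\end{abstract}

\maketitle

\section{Introduction}

The two-dimensional continuum Gaussian free field (GFF) $\Gamma$ has no values at points, but it does have level lines. Schramm and Sheffield \cite{SS2} constructed them as SLE$_4$ curves across which the field jumps by a fixed amount $2\lambda$, the height gap. From these curves one builds the two-valued sets $\Aa_{-a,b}$ \cite{ASW} and the first passage sets $\Aa_{-a}$ \cite{ALS1}, which play the role of the level sets attached to the boundary. For instance, $\Aa_{-2\lambda,2\lambda}$ is a CLE$_4$ carpet.

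All these objects are defined through a Markov property. The most direct way to test the name ``level line'' is to smooth the field. The convolution $\Gamma_\eps=\Gamma*\rho_\eps$ is a smooth function and has contour lines in the ordinary sense. \textit{Do they converge to the level lines of $\Gamma$ as $\eps\to0$?} One expects so, in line with the prediction that contours of logarithmically rough Gaussian surfaces have universal exponents \cite{KH}.

The answer is known for lattice approximations. The contours of the discrete GFF on the triangular lattice converge to SLE$_4$ \cite{SS1}, and those of the piecewise linear projections of $\Gamma$ converge in probability \cite{SS2}. Miller \cite{Mi} extended the first result to Ginzburg--Landau fields. On metric graphs, level sets converge to first passage sets and to excursion clusters \cite{ALS2,ALS3}. For bounds on crossing probabilities in these models, see \cite{DL,DWW} and the recent work \cite{FX}. These proofs use the exact Markov property of the approximating field. In particular, the height gap lemma of \cite{SS1} rests on the fact that conditioning on a contour only constrains the signs at the adjacent vertices. The field $\Gamma_\eps$ has no such property, and we are not aware of an earlier convergence result for its contours.

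Our starting point is the work of Aru and Sep\'ulveda \cite{AS} on two-valued sets. Their key idea is that such a set is pinned down by its boundary values, so that one is free to explore it in whichever way makes a given property visible. They use this to lower a level in many small steps, and to read off the values of the levels from the way loops touch. Among other things, they find that $2\lambda$ is the threshold for level set percolation from boundary to boundary. We apply the same idea to an exploration that takes small shortcuts. Its boundary values show that it has lowered the level, and the threshold of \cite{AS} tells us how far this can go.

\subsection{An overview of results}
We state the results loosely here. The precise versions are Proposition \ref{prop:cont} and Theorems \ref{thm:sle} and \ref{thm:cle}. The kernel $\rho$ is any smooth, compactly supported probability density, with no symmetry assumed.
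\begin{itemize}
\item Every curve inside the first passage set of $\Gamma$ of level $c$ is uniformly close to a curve on which $\Gamma_\eps>c+\lambda$.
\item If $\Gamma$ has boundary values $\lambda$ and $-\lambda$ on two complementary arcs, then the zero contour of $\Gamma_\eps$ between the two marked points converges to the SLE$_4$ level line of $\Gamma$.
\item If $\Gamma$ has zero boundary values, then the outermost contours of $\Gamma_\eps$ at heights $\pm\lambda$ converge to the loops of $\Aa_{-2\lambda,2\lambda}$, with the correct signs.
\end{itemize}
Contours are observed at a distance $\eta$ from the boundary, and $\eta\to0$ after $\eps\to0$. Their convergence is in the Hausdorff distance. We do not prove convergence as parametrised curves.

The proof runs as follows. Let $\kappa$ be the largest shift such that paths of the metric graph GFF above $c$ are followed by paths of the mollified field above $c+\kappa$. Suppose that the mollified field makes, with positive probability, a connection that this rule does not predict. We plant such shortcuts in a sparse family of small boxes, and compare their effect with that of adding small bumps to the field. Gaussian integration by parts shows that the bumps lower the boundary values of a cluster by a fixed amount. This improves $\kappa$, which is impossible. Hence there are no shortcuts, at least along a subsequence, and planar duality gives $\kappa\ge\lambda$.

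Arguing from an optimal constant is borrowed from the proof of uniqueness of the Liouville quantum gravity metric by Gwynne and Miller \cite{GM}. The comparison of a local enhancement with a change of parameter goes back to Aizenman and Grimmett \cite{AG}.

Section \ref{s:prel} contains the estimates on the metric graph GFF that we need. In Section \ref{s:basic} we show that some finite shift works. Section \ref{s:sprinkle} studies the effect of the bumps, and Section \ref{s:gap} proves the height gap theorem. In Section \ref{s:conv} we deduce the convergence of contours.

\section{Preliminaries on the metric graph GFF and optional sets}\label{s:prel}

We normalise the GFF so that its Green's function behaves like $\frac1{2\pi}\log(1/|x-y|)$. Then $\lambda=\sqrt{\pi/8}$. Distances are taken in the supremum norm, $\Lambda_r(x)=x+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$. Our reference domain is $\Lambda=\Lambda_1$. We assume that $\rho$ is supported in $\Lambda$, and set $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$.

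We work on the metric graph of $N^{-1}\Z^2$, each edge having resistance one, and boxes are rounded to lattice boxes. The Dirichlet form and norm are $(\cdot,\cdot)_\nabla$ and $\|\cdot\|$. The zero boundary GFF on a subset $O$ of the metric graph is $\phi^O$, and $\phi=\phi^\Lambda$. A \emph{$c$-path} is a path on which the field is at least $c$. A fixed level is a.s.\ not a local extremum, so strict and weak inequalities give the same connections. Standard random walk estimates \cite{LL} are used without comment.

\subsection{Known results}\label{ss:known}
We rely on the following facts.
\begin{enumerate}
\item[(a)] \emph{Markov property} \cite{Lu}. Let $A\supseteq\partial\Lambda$ be a random compact set with finitely many components. It is \emph{optional} if, for every open $O$, the event $\{A\subseteq O\}$ is determined by $\phi|_O$ and by variables independent of $\phi$. Let $\F_A$ be generated by $A$, $\phi|_A$ and these variables. Given $\F_A$, the field off $A$ is $h_A+\phi^{\Lambda\setminus A}$, where $h_A$ is the harmonic extension of $\phi|_A$.

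\item[(b)] \emph{Isomorphisms} \cite{Lu,LW,ALS2}. For boundary values $u\ge0$, half the square of the field is the occupation field of a critical loop soup together with a Poisson process of boundary-to-boundary excursions. The intensity of the latter is $u(x)u(y)/2$ times the excursion measure from $x$ to $y$. The clusters of these paths are the sign clusters of the field, and those containing an excursion are positive. If the boundary consists of two sets with values $s,t>0$ and effective conductance $\mathcal C$, then they are not joined by a positive path with probability $e^{-2st\mathcal C}$. Finally, weighting the law of $|\phi|$ by $\phi(x)\phi(y)$ amounts to adding to the soup a path from $x$ to $y$, under the path measure of total mass $G(x,y)$ (Dynkin's isomorphism).

\item[(c)] \emph{Clusters} \cite[Theorems 1--3]{ALS3}. A zero boundary GFF $\Gamma$ in a bounded simply connected domain determines signed excursion clusters $C_k$ and measures $\nu_k$ with support $C_k$. The $C_k$ are disjoint continua, and only finitely many have diameter larger than any given number. Couple metric graph GFFs so that they converge to $\Gamma$. Then the $k$-th largest sign cluster, its sign, and the measure $\nu_k^N$ with density $|\phi|$ on it converge in probability to $C_k$, its sign, and $\nu_k$.

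\item[(d)] \emph{First passage sets} \cite{ALS1,ALS2}. In the same coupling, also with piecewise constant boundary values, the union of the boundary and the $c$-paths starting from it converges in probability to the first passage set $\Aa_c$. This set is uniquely characterised by its boundary values, and for zero boundary values $\Aa_{-a}=\overline{\bigcup_b\Aa_{-a,b}}$. We write $\V_t(\Gamma)=\Aa_{-t}(-\Gamma)$.

\item[(e)] \emph{Touching the boundary} \cite[Sections 3.3, 3.5 and 3.6]{AS}. Take zero boundary values in a Jordan domain $D$. The loops of $\Aa_{-2\lambda,2\lambda}$ do not touch $\partial D$, and any two boundary points are joined by a path in $\Aa_{-2\lambda,2\lambda}$ whose interior lies in $D$. In contrast, let $0<t<2\lambda$ and fix two boundary points. Then a.s.\ some component of $D\setminus\V_t$ is bounded by a Jordan curve that meets both arcs between these points, and contains no arc of $\partial D$.
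\end{enumerate}

For a function $g$ vanishing on the boundary, the Cameron--Martin formula gives
\begin{equation}\label{eq:CM}
\P(\phi+g\in E)\le e^{\|g\|^2/2}\,\P(\phi\in E)^{1/2},\qquad |\P(\phi+g\in E)-\P(\phi\in E)|\le\|g\|.
\end{equation}
Consider events that depend only on the field in a fixed compact subset of the domain. By (a) and \eqref{eq:CM}, if such an event has small probability, then this remains true, uniformly in $N$, when we change the domain or the boundary values, or add a fixed Lipschitz function. We refer to this as \emph{absolute continuity}.

We also need a smooth mean value kernel. Let $G$ be the Green's function of $\Lambda_r(z)$ with pole at the vertex $z$, and let $\chi$ be a smooth cut-off at scale $r$ equal to $1$ near $z$. The signed measure $\mu_z^r=\delta_z+\Delta(\chi G)$ satisfies $\mu_z^r(h)=h(z)$ for $h$ harmonic in $\Lambda_r(z)$. Its density and the discrete derivatives of its density are bounded after rescaling by $r$. The variance of $\phi(\mu_z^r)$ is at most $C\log(2/r)$.

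\subsection{Paths of the metric graph GFF}

\begin{lemma}\label{lem:basic}
Fix $\tau>0$ and $c\in\R$. In the following statements we first take the upper limit as $N\to\infty$.
\begin{enumerate}
\item The probability that a given annulus in the interior of $\Lambda$ contains no circuit which is a $(-M)$-path tends to $0$ as $M\to\infty$. So does the probability that $\Lambda_{1-\tau}$ contains an $M$-path of diameter $\tau$.
\item Let $A\supseteq\partial\Lambda$ be deterministic, with components of diameter at least $\tau$. The probability that a sign cluster of $\phi^{\Lambda\setminus A}$ contains both a point at distance at least $\tau$ from $A$ and a point within $\eta$ of $A$ tends to $0$ as $\eta\to0$, uniformly in $A$.
\item With probability tending to $1$ as $\theta\to0$, the following holds. If $x,y\in\Lambda_{1-\tau}$ lie on $c$-paths of diameter at least $\tau$ and $|x-y|\le\theta$, then they are joined by a $c$-path in $\Lambda_\tau(x)$.
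\end{enumerate}
\end{lemma}

\begin{proof}
(1) The excursions that contain a circuit in the annulus have mass bounded below. Apply (b) to $\phi+M$. For the second claim, apply the first one to $-\phi$ in finitely many small annuli.

(2) Let $O=\Lambda\setminus A$ and $r=\tau/20$. It suffices to treat clusters meeting a given box $Q=\Lambda_r(x)$ with $\Lambda_{10r}(x)\subseteq O$. Write $\phi^O=\phi^{O\setminus Q}+h$, and let $\zeta$ be a cut-off equal to $0$ on $\Lambda_{2r}(x)$ and to $1$ off $\Lambda_{3r}(x)$. By harmonicity $\|\zeta h\|^2=\int h^2|\nabla\zeta|^2$, and this has mean at most $C(\tau)$. By \eqref{eq:CM}, it is enough to rule out a cluster of the loop soup in $O\setminus Q$ that joins $\Lambda_{3r}(x)$ to the $\eta$-neighbourhood of $A$.

Give $Q$ the boundary value $M$, and let $K$ be the union of $Q$ and the clusters attached to it. For large $M$, it is likely that an excursion contains a circuit in $\Lambda_{5r}(x)\setminus\Lambda_{3r}(x)$. In that case, a cluster as above brings $K$ within $\eta$ of $A$. The concentric lattice squares around such a place meet both sets, so that $\Cond(K,A)\ge C^{-1}\log(\tau/\eta)-C$.

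Now also give $A$ a boundary value $t>0$. If $Q$ is not joined to $A$, then no excursion from $A$ to $A$ hits $K$. By (b),
\[\E\exp\big(-\tfrac{t^2}2(\Cond(K,A)-\Cond(Q,A))\big)\ge\exp(-2Mt\Cond(Q,A)).\]
Since $\Cond(Q,A)\le C$, taking $t$ small shows that $\Cond(K,A)$ is tight. This proves (2).

(3) It suffices to treat $x\in\Lambda_r(w)$ for a fixed $w$, with $r=\tau/20$. Take a smooth, compactly supported $g$ that equals $-c$ on $\Lambda_{3r}(w)$, equals $-M$ on $\Lambda_{5r}(w)\setminus\Lambda_{4r}(w)$, and is at most $-c$ on $\Lambda_{5r}(w)$. For large $M$, by (1), it is likely that no positive cluster of $\phi+g$ leaves $\Lambda_{5r}(w)$ from $\Lambda_{3r}(w)$. The points $x$ and $y$ lie in positive clusters of $\phi+g$ of diameter at least $r/2$. By (c) and \eqref{eq:CM}, these clusters coincide for small $\theta$, outside an event of small probability. Inside $\Lambda_{5r}(w)$, a positive path of $\phi+g$ is a $c$-path of $\phi$.
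\end{proof}

The next lemma is the form in which boundary values will pin down a set.

\begin{lemma}\label{lem:trap}
Let $a<c$. Consider a sequence of optional sets $A$, with $N\to\infty$, whose components have diameter bounded below. Suppose that for every $\eta>0$,
\[\sup_z\E\big[(h_A(z)-a)_+;\ \dist(z,A)\ge\eta\big]\to0.\]
Then for every $\tau>0$, with probability tending to $1$, all $c$-paths that meet $A$ stay within $\tau$ of $A$.
\end{lemma}

\begin{proof}
The function $(h_A-a)_+$ is subharmonic off $A$. Its supremum over the points at distance at least $3\eta$ from $A$ is thus bounded by $C(\eta)$ times its average over the points at distance at least $\eta$. So this supremum tends to $0$ in probability. A $c$-path violating the conclusion then contains a piece, going from distance $\tau$ to distance $3\eta$, on which $\phi-h_A>0$. Apply Lemma \ref{lem:basic}(2) given $\F_A$, and let $\eta\to0$.
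\end{proof}

\subsection{Harmonic measure of sparse sets}
Call a pair $(A,z)$ \emph{$\eta$-admissible} if $A\supseteq\partial\Lambda$ has components of diameter at least $\eta$ and $\dist(z,A)\ge\eta$. Let $\omega$ be the harmonic measure on $A$ seen from $z$. There is $\beta>0$ such that
\begin{equation}\label{eq:beurling}
\omega(\Lambda_r(x))\le C(r/r')^\beta\,\omega(\Lambda_{r'}(x)),\qquad r\le r'\le\eta/2.
\end{equation}
Indeed, assume that $\Lambda_r(x)$ meets $A$ and $r'\ge8r$. A walk that has reached $\Lambda_{r'/4}(x)$ stops in $\Lambda_{r'}(x)$ with probability bounded below. By the Beurling estimate, it stops in $\Lambda_r(x)$ with probability at most $C(r/r')^\beta$.

The points $x_i$ of $\delta\Z^2\cap\Lambda$ will be called \emph{sites}. Set $\omega_i=\omega(\Lambda_{20\delta}(x_i))$, so that $\sum_i\omega_i\le C$. A random set $\mathcal D$ of sites is \emph{$q$-sparse} if $\P(J\subseteq\mathcal D)\le q^{|J|}$ for every $J$.

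\begin{lemma}\label{lem:sparse}
If $\mathcal D$ is $q$-sparse and $\delta\le\eta/200$, then
\[\sum_{i\in\mathcal D}\omega_i\le Cq^{\beta/8}\quad\text{for all $\eta$-admissible }(A,z),\]
outside an event of probability at most $C(\eta)q^{1/4}2^{-k_*}$. Here $k_*=k_*(\delta,q,\eta)\ge0$ tends to infinity as $\delta\to0$.
\end{lemma}

\begin{proof}
We may assume that $q$ is small. Let $\ell_k=2^k\lceil q^{-1/8}\rceil$ and $L_k=\ell_1\cdots\ell_k$. Partition the sites into nested blocks, those of level $k$ having $L_k\times L_k$ sites. A block of level $0$ is bad if it lies in $\mathcal D$. A block of higher level is bad if it has at least two bad children. A bad block of level $k$ contains a binary tree of $2^k$ distinct sites of $\mathcal D$, so its probability is at most
\[q^{2^k}\prod_{j=1}^k(\ell_j^4)^{2^{k-j}}\le(Cq^{1/2})^{2^k}.\]
Let $k_*$ be the largest $k$ with $200\delta L_k\le\eta$. There are at most $C(\eta)\ell_{k_*+1}^2$ blocks of level $k_*$, so the probability that one of them is bad satisfies the stated bound.

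If none is bad, each site of $\mathcal D$ lies in a block of some level $k<k_*$ that is the only bad child of its parent. By \eqref{eq:beurling}, the sites of this child contribute at most $C\ell_{k+1}^{-\beta}$ times the harmonic measure of a bounded enlargement of the parent. These enlargements have bounded overlap. Summing over the parents and over $k$ gives $C\sum_k\ell_{k+1}^{-\beta}\le Cq^{\beta/8}$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $U_i=\Lambda_{7\delta}(x_i)$. For each site with $U_i\subseteq\Lambda$, let $E_i$ be an event determined by the field in $\Lambda_{5\delta}(x_i)$, such that $\P(\phi^{U_i}+a\in E_i)\le q$ for all $a\in\R$. Then $\{i:\phi\in E_i\}$ is $Cq^{\beta'}$-sparse, for absolute constants $C,\beta'>0$.
\end{lemma}

\begin{proof}
Passing to a fixed fraction of $J$, we may assume that the boxes $U_i$, $i\in J$, are disjoint. Given the field outside them, write $\phi=\phi^{U_i}+h_i$ in $U_i$. Let $D_i$ be the Dirichlet energy of $h_i$ in $\Lambda_{6\delta}(x_i)$. By the Poincar\'e inequality, $h_i$ agrees on $\Lambda_{5\delta}(x_i)$ with a constant plus a function $g_i$ that vanishes on $\partial U_i$ and has $\|g_i\|^2\le CD_i$. The Cameron--Martin formula and H\"older's inequality bound the conditional probability of $E_i$ by $q^{\beta''}e^{D_i/4}$, for some $\beta''>0$.

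The sum $\sum_JD_i$ is a quadratic form in $\phi$. It is dominated by the Dirichlet form, because harmonic extension decreases energy. Its mean is at most $C|J|$, because the gradient of $h_i$ on an edge of $\Lambda_{6\delta}(x_i)$ has variance $O((\delta N)^{-2})$. Diagonalising the form gives $\E\exp(\sum_JD_i/4)\le e^{C|J|}$.
\end{proof}

\section{Basic properties of the mollified level sets}\label{s:basic}

For a field $\psi$ on the metric graph, extend its vertex values to a function on the plane that is constant on the dual squares and vanishes outside the domain. Let $f(\psi)$ be the convolution of this function with $\rho_\eps$, and set $f=f(\phi)$. From now on, limits are taken as
\[\eps\to0\quad\text{and}\quad\eps N\to\infty.\]
We write \emph{w.h.p.} for ``with probability tending to $1$'' in this limit. Connections in the level sets of $f$ are made by continua. The aim of this section is to show that they differ from those of $\phi$ by at most a bounded shift of the level.

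\subsection{Exploring a level set of $f$}
Let $g$ be a smooth function with bounded gradient, and let $S\subseteq T$ be closed sets. Assume that $S$ is either a box or the closure of $\R^2\setminus\Lambda_2$. Let $B$ be the union of $S$ and the components of $\{f\ge g\}\cap T$ that meet $S$. Let $A$ consist of $\partial\Lambda$ and the points of the metric graph within $3\eps$ of $B$. Then $A$ is optional.

Start a random walk at $z$ and stop it at the first vertex $y$ within $2\eps$ of $A$. If $\partial B$ comes within $10\eps$ of $y$, let $f^*(y)$ be the value of $f$ at a nearest point of $\partial B$. Otherwise $y$ is close to $\partial\Lambda$, and we set $f^*(y)=0$. Write $\omega^*_z$ for the law of $y$.

\begin{lemma}\label{lem:harm}
There is a constant $C_0$ such that, for every $\eta>0$, one has
\[|h_A(z)-\omega_z^*(f^*)|\le Y\quad\text{whenever }\dist(z,A)\ge\eta,\]
where $Y$ is a random variable with $\E(Y-C_0)_+\to0$.
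\end{lemma}

\begin{proof}
Use sites with spacing $\delta=\eps$, and let $O_i$ be the supremum of $|\phi(\mu_y^\eps)-f(y')|$ over $y,y'\in\Lambda_{20\eps}(x_i)$. Each of these differences is the integral of $\phi$ against a smooth kernel of total mass zero at scale $\eps$. By the Poincar\'e inequality, $O_i$ is a $C$-Lipschitz function of $\phi$ for the Dirichlet norm on $\Lambda_{30\eps}(x_i)$. The same bound holds for the rescaled derivatives of the differences in $y$ and $y'$, so $\E O_i\le C$.

Hence $\sum_{i\in J}O_i$ has mean at most $C|J|$ and Lipschitz constant at most $C|J|^{1/2}$. By Gaussian concentration, $\{i:O_i>t\}$ is $e^{-t^2/C}$-sparse for all large $t$. Let $W$ be the supremum of $\sum_i\omega_iO_i$ over $\eta/2$-admissible pairs. Summing Lemma \ref{lem:sparse} over integers $t$ gives $\E(W-C_0)_+\to0$, by dominated convergence.

Finally, $h_A(z)=\sum_y\omega_z^*(y)h_A(y)$, and $h_A(y)=\E[\phi(\mu_y^\eps)\mid\F_A]$. Both $\omega_z^*$ and $f^*$ are $\F_A$-measurable, so we can take $Y=\E[W\mid\F_A]$.
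\end{proof}

\begin{lemma}\label{lem:wall}
Fix an axis-parallel rectangle in the interior of $\Lambda$, and a direction. The upper limit of the probability that $\{f\ge-M\}$ does not cross the rectangle in this direction tends to $0$ as $M\to\infty$. The same is true of the probability that $\{f\ge M\}\cap\Lambda_{1-\tau}$ contains a continuum of diameter $\tau$.
\end{lemma}

\begin{proof}
The second claim follows from the first one, applied to $-\phi$ in finitely many rectangles. For the first, say that the direction is horizontal. Let $I$ be a horizontal segment from the left side of $\Lambda$, through the centre of the rectangle, to a point $x_1$ slightly beyond it. Let $T_k$ be the closed $kw$-neighbourhood of $I\cup(\R^2\setminus\Lambda)$. Take $w$ so small that a continuum in $T_3$ from $\partial\Lambda$ to $\Lambda_w(x_1)$ has to cross the rectangle.

Let $g$ take values in $[-M,M']$, with $g=-M$ on $T_1$ and $g=M'$ off $T_2$. Let $S$ be the closure of $\R^2\setminus\Lambda_2$. Since $B$ contains the complement of $\Lambda_{1+\eps}$, the value $f^*$ is always taken on $\partial B$. We shall use that $h_A(z)=\E[\phi(\mu^{\eta/2}_z)\mid\F_A]$ when $\dist(z,A)\ge\eta$, so that
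\begin{equation}\label{eq:subg}
\P\big(|h_A(z)|\ge t,\ \dist(z,A)\ge\eta\big)\le2\exp\big(-t^2/(C\log(4/\eta))\big).
\end{equation}

First take $T=T_3$. Then $f\ge g$ on $\partial B$. Suppose that $B$ reaches $\partial T_3$ at a point $x$. There is a point $z$ near $x$, taken from a finite set depending only on $w$, at distance at least $w/20$ from $T_3$, from which the walk stops in $\Lambda_{w/2}(x)$ with probability at least some $c_1>0$. With $M'=2M/c_1$, Lemma \ref{lem:harm} gives $h_A(z)\ge M-Y-o(1)$. By \eqref{eq:subg}, this is unlikely for large $M$.

It is therefore likely that the set $B$ defined with $T=\R^2$ is contained in $T_3$. For this set, $f=g$ on $\partial B$. Put $\eta=M^{-2/\beta}$, and suppose that $B$ misses $\Lambda_w(x_1)$. Moving along $I$ from $x_1$, we find a point $z$, among $C/\eta$ fixed points, whose distance to $A$ lies in $[\eta,3\eta]$. By the Beurling estimate, the walk from $z$ stops in $T_1$ except with probability $C(w)\eta^\beta$. Thus $h_A(z)\le-M+C(w)+Y+o(1)$. By \eqref{eq:subg} and a union bound, this too is unlikely for large $M$.
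\end{proof}

\subsection{Following paths}

\begin{defn}
A continuum \emph{$\tau$-follows} a path if it lies within $\tau$ of the path and comes within $\tau$ of both its endpoints. We say that $(\mathrm P_\kappa)$ holds if the following is true w.h.p., for every $c\in\R$ and $\tau>0$. Every $c$-path in $\Lambda_{1-2\tau}$ whose endpoints are at least $\tau$ apart is $\tau$-followed by a continuum in $\{f\ge c+\kappa\}$.
\end{defn}

By absolute continuity, it is enough to check this for one value of $c$.

\begin{lemma}\label{lem:reduce}
\begin{enumerate}
\item Fix $c$ and $\kappa$. Suppose that for all disjoint boxes $S,T$ in the interior of $\Lambda$ and all $\tau>0$, the following holds w.h.p. If a $c$-path joins $S$ to $T$, then a continuum in $\{f\ge c+\kappa\}$ comes within $\tau$ of both. Then $(\mathrm P_\kappa)$ holds.
\item If $(\mathrm P_{\kappa'})$ holds for all $\kappa'<\kappa$, then so does $(\mathrm P_\kappa)$. Moreover, for fixed $c$ and $\tau$, the continua can be found in $\{f\ge c+\kappa+\eta\}$, outside an event whose limiting probability tends to $0$ with $\eta$.
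\end{enumerate}
\end{lemma}

\begin{proof}
Using a fine grid, both claims reduce to finitely many statements about paths from a box $S$ to a box $T$ inside a finite union of boxes $V$. We write $V^\tau$ for the $\tau$-neighbourhood of $V$.

(1) Let $E$ be the event that the following three things happen: a $c$-path joins $S$ to $T$ in $V$; no continuum of $\{f\ge c+\kappa\}$ joins $S^\tau$ to $T^\tau$ in $V^{3\tau}$; and no such continuum joins $S^\tau$ to $\partial V^{3\tau}$. By assumption, $\P(\phi\in E)\to0$. Let $g\le0$ be smooth and compactly supported, equal to $0$ on $V^\tau$ and to $-M$ on $V^{3\tau}\setminus V^{2\tau}$. By \eqref{eq:CM}, $\P(\phi+g\in E)\to0$. If the first two conditions hold for $\phi$, they hold for $\phi+g$. For large $M$, the third one is likely to hold for $\phi+g$, by Lemma \ref{lem:wall}. Hence the probability that $\phi$ satisfies the first two conditions tends to $0$.

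(2) By \eqref{eq:CM}, the probability that $S$ and $T$ are joined in $V$ by a $c$-path but not by a $(c+2\eta)$-path is $O(\eta)$. Apply $(\mathrm P_{\kappa-\eta})$ at level $c+2\eta$.
\end{proof}

\begin{prop}\label{prop:start}
Property $(\mathrm P_\kappa)$ holds for some $\kappa\in\R$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:harm} with a box $S$, with $g=1$ and with $T=\R^2$. On $\partial B$ we have $f\le1$, so $h_A\le1+Y$ away from $A$. By Lemma \ref{lem:trap}, w.h.p.\ every $(C_0+2)$-path from $S$ stays within $\tau$ of $B\cup\partial\Lambda$. Lemma \ref{lem:reduce}(1) now applies with $\kappa=-C_0-1$.
\end{proof}

\section{Lowering the level by sprinkling}\label{s:sprinkle}

In this section we add small bumps to the field at a sparse set of places, and show that the clusters at level $1$ then have boundary values uniformly below $1$. The point is that the choice of places may depend on the field, and need not do so monotonically.

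Consider the sites with $U_i\subseteq\Lambda$. Set
\[Q_i=\Lambda_{3\delta}(x_i),\qquad b_i=\tfrac12\big(1-|\cdot-x_i|/\delta\big)_+,\qquad X_i(\psi)=(\psi,b_i)_\nabla.\]
Then $\|b_i\|=1$, and $\sum_ib_i\ge1/4$ at distance at least $10\delta$ from $\partial\Lambda$. We drop the index for the site at the origin. Give the sites i.i.d.\ fair marks in $\{0,1\}$. A site is a \emph{candidate} if it has mark $1$ and all other sites within $10\delta$ have mark $0$. Say that a field \emph{shields} $i$ if it has a circuit in $\Lambda_{5\delta}(x_i)\setminus\Lambda_{4\delta}(x_i)$ that is a $1$-path.

Let $\G$ be a measurable set of fields on $Q$ such that, for all $a\in\R$ and $j\in\{-1,0,1\}$,
\begin{equation}\label{eq:good}
\P\big(\phi^U+a+jb\notin\G,\text{ and $\phi^U+a$ does not shield the origin}\big)\le q_*.
\end{equation}
Let $\alpha_i(\psi)$ be the indicator that $X_i(\psi)\le R$ and that $\psi|_{Q_i}$, translated to the origin, lies in $\G$. Given the marks and an independent GFF $\phi_0$, we \emph{raise} each candidate $i$ independently with probability $p\alpha_i(\phi_0)$, and set
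\[\hat\phi=\phi_0+\sum_{i\text{ raised}}b_i.\]
Fix a box $S$ in the interior of $\Lambda$. Let $K(\psi)$ be the union of $S$ and the $1$-paths of $\psi$ that start from $S$. Let $I(\psi)$ be the set of candidates $i$ such that $Q_i$ meets $K(\psi)$. The set
\[A=\partial\Lambda\cup K(\hat\phi)\cup\bigcup_{i\in I(\hat\phi)}Q_i\]
is optional for $\phi_0$.

\begin{prop}\label{prop:sprinkle}
There are absolute constants $q_*,R,p_*,m>0$ with the following property. Fix $0<p\le p_*$ and $\eta>0$. As $\delta\to0$ and $\delta N\to\infty$, uniformly over the sets $\G$ satisfying \eqref{eq:good},
\[\sup_z\E\big[(h_A(z)-1+mp)_+;\ \dist(z,A)\ge\eta\big]\to0.\]
\end{prop}

\begin{proof}
\textit{Step 1: a change of measure.}
Let $\check\phi$ be obtained from $\phi_0$ by adding only the raised bumps with $i\in I(\hat\phi)$. It agrees with $\hat\phi$ near $K(\hat\phi)$, so $K(\check\phi)=K(\hat\phi)$.

Fix the marks and a set $J$ of candidates, and let $\phi_J$ be obtained by adding only the raised bumps in $J$. For the same reason, $I(\hat\phi)=J$ if and only if $I(\phi_J)=J$. The law of $\phi_J$ has density $\prod_{i\in J}R_i$ with respect to that of the GFF, where
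\[R_i(\psi)=1-p\alpha_i(\psi)+p\alpha_i(\psi-b_i)e^{X_i(\psi)-1/2}.\]
Summing over $J$, the law of $\check\phi$ has density $Z=\prod_{i\in I(\psi)}R_i(\psi)$.

Let $L=e^{R+1/2}$ and $r(x)=\min(e^{x-1/2},L)-1$. Then
\[R_i=1+p\,(r(X_i)+e_i),\]
where $|e_i|\le2L$, and $e_i=0$ if $\alpha_i(\psi)=\alpha_i(\psi-b_i)=1$. We take $p_*=1/(2L)$, so that $R_i\in[1/2,2]$. In Steps 2 and 3, expectations involving $Z$ are over a GFF $\psi$ and independent marks.

\smallskip
\textit{Step 2: integration by parts.}
Fix $z$, and write $K=K(\psi)$, $I=I(\psi)$ and $\mu=\mu_z^{\eta/2}$. Let $\mathcal A$ be the event that $\dist(z,K\cup\partial\Lambda)\ge\eta$ and $\dist(K,\partial\Lambda)\ge10\delta$. On this event, let $h$ be the harmonic extension of $\psi$ from $K\cup\partial\Lambda$, and let $\omega$ be the harmonic measure from $z$. Let $G$ be the Green potential of $\mu$ in $\Lambda\setminus K$. Off $\Lambda_{\eta/2}(z)$, it is the Green's function with pole at $z$. For $v\ge0$, set
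\[F=\1_{\mathcal A}\exp\big(v(\psi(\mu)-1)-\tfrac12v^2\|G\|^2\big),\qquad\Phi(v)=\E[ZF].\]
We are going to show that, locally uniformly in $v$,
\begin{equation}\label{eq:ode}
\Phi'(v)\le-mp\,\Phi(v)+o(1).
\end{equation}

Condition on $K$, $\psi|_K$ and the marks. Weighting by $F$ shifts the mean of $\psi$ by $vG$. Under the weighted law, for $u$ vanishing on $K\cup\partial\Lambda$, the variable $\Xi(u)=(\psi-h-vG,u)_\nabla$ is a centred Gaussian whose covariance with $\psi(y)$ is $u(y)$. Moreover,
\begin{equation}\label{eq:deriv}
\Phi'(v)=\E[ZF(h(z)-1)]+\E[ZF\,\Xi(G)].
\end{equation}
We have $\psi\le1$ on $\partial K$ and $\psi=0$ on $\partial\Lambda$. Hence $h(z)-1\le-\omega(\partial\Lambda)$.

For $i\in I$, let $u_i=\zeta_iG$, where $\zeta_i$ is a cut-off equal to $1$ on $Q_i$ and supported in $\Lambda_{4\delta}(x_i)$. By harmonicity,
\[\|u_i\|^2=\int G^2|\nabla\zeta_i|^2\le C\max_{\Lambda_{4\delta}(x_i)}G^2\le C\omega_i^2.\]
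The last bound holds because $K$ is connected and meets $Q_i$. Indeed, the Green's function between $\partial\Lambda_{5\delta}(x_i)$ and $\Lambda_{4\delta}(x_i)$ is then bounded, and a walk from $\partial\Lambda_{5\delta}(x_i)$ stops in $\Lambda_{20\delta}(x_i)$ with probability bounded below. If $\psi$ shields $i$, the shielding circuit belongs to $K$, so $u_i=0$. We also have $(u_i,b_i)_\nabla=(G,b_i)_\nabla=-\omega(b_i)$.

The function $G-\sum_Iu_i$ vanishes on all the boxes $Q_i$ with $i\in I$. Under the weighted conditional law, $\Xi(G-\sum_Iu_i)$ is therefore independent of $Z$. Similarly, $\Xi(u_i)$ is independent of $Z_i=Z/R_i$. It follows that
\[\E[ZF\,\Xi(G)]=p\,\E\Big[F\sum_{i\in I}Z_i\,(r(X_i)+e_i)\,\Xi(u_i)\Big].\]
In the terms with $r(X_i)$, Gaussian integration by parts replaces $r(X_i)\Xi(u_i)$ by $-\omega(b_i)r'(X_i)$. In the others, for any $\vartheta>0$, we use
\[|e_i\Xi(u_i)|\le\vartheta\,\Xi(u_i)^2/\|u_i\|+\vartheta^{-1}e_i^2\|u_i\|\]
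and the independence of $\Xi(u_i)$ and $Z_i$. Let $\mathcal D$ be the set of unshielded $i\in I$ with $e_i\ne0$. Since $Z/2\le Z_i\le2Z$, we obtain
\begin{equation}\label{eq:ibp}
\E[ZF\,\Xi(G)]\le p\,\E\Big[ZF\Big(-\frac12\sum_{i\in I}\omega(b_i)r'(X_i)+C\vartheta+\frac{CL^2}\vartheta\sum_{i\in\mathcal D}\omega_i\Big)\Big].
\end{equation}

\smallskip
\textit{Step 3: the bumps win.}
If $\omega(b_i)>0$, then $i\in I$ exactly when $i$ is a candidate. Changing the marks within $10\delta$ of $x_i$ leaves $F$ unchanged and changes $Z$ by a bounded factor. So in \eqref{eq:ibp} we may extend the first sum to all sites, at the price of replacing $1/2$ by an absolute constant $c_2\in(0,1)$.

We now estimate the two sums at $\psi=\check\phi$. We have $|X_i(\check\phi)-X_i(\phi_0)|\le1$, and $X_i(\phi^{U_i}+a)$ is a standard Gaussian for every $a$. By Lemmas \ref{lem:sparse} and \ref{lem:local}, there is an absolute constant $R_0$ such that, with probability tending to $1$, the sites with $|X_i(\check\phi)|>R_0$ satisfy $\sum\omega_i\le1/8$. Taking $R\ge R_0$, we get
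\[c_2\sum_i\omega(b_i)r'(X_i)\ge4m\big(\omega(K)-\tfrac12\big),\qquad\text{where }m=c_2e^{-R_0-1}/16.\]
Choose $\vartheta$ so that $C\vartheta\le m/2$.

For $i\in I$, the restriction of $\check\phi$ to $Q_i$ is $\phi_0$ or $\phi_0+b_i$. So if $i\in\mathcal D$, then $\phi_0$ does not shield $i$, and $\alpha_i$ vanishes at one of $\phi_0$ and $\phi_0\pm b_i$. Put $q_*=e^{-(R-1)^2/2}$. By \eqref{eq:good}, this event satisfies the hypothesis of Lemma \ref{lem:local} with $q=4q_*$. Thus $\sum_{\mathcal D}\omega_i\le Cq_*^{\beta\beta'/8}$ with probability tending to $1$. As $L=e^{R+1/2}$, we can choose $R$ so large that the last term in the bracket of \eqref{eq:ibp} is at most $m/2$.

The exceptional events contribute $o(1)$. Indeed, the bracket is bounded, and $F(\check\phi)\le e^{v\phi_0(\mu)}$ is bounded in $L^2$. Since $4mp\le1$ and $\omega(K)+\omega(\partial\Lambda)=1$, inserting these bounds in \eqref{eq:deriv} gives \eqref{eq:ode}.

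\smallskip
\textit{Step 4: conclusion.}
As $\Phi(0)\le1$, we have $\Phi(v)\le e^{-mpv}+o(1)$. On the other hand, $\Phi(v)=\E F(\check\phi)$, and $\check\phi(\mu)=\phi_0(\mu)$ on $\mathcal A$. Given $\F_A$, the variable $\phi_0(\mu)$ is Gaussian with mean $h_A(z)$. Its variance differs from $\|G\|^2$ by at most $\max_AG$, which is $O(\delta^\beta)$ by the Beurling estimate. Hence
\[\E\big[e^{v(h_A(z)-1+mp)};\ \mathcal A\big]\le1+o(1)\quad\text{for every }v\ge0.\]
This implies that $\E[(h_A(z)-1+mp)_+;\mathcal A]\to0$.

Finally, $1$-paths of $\hat\phi$ are positive paths of $\phi_0$. By Lemma \ref{lem:basic}(2), the probability that $K(\hat\phi)$ comes within $10\delta$ of $\partial\Lambda$ tends to $0$. Since $h_A(z)$ is bounded in $L^2$ on $\{\dist(z,A)\ge\eta\}$, the proposition follows.
\end{proof}

\section{The height gap for the mollified field}\label{s:gap}

\begin{thm}\label{thm:gap}
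Property $(\mathrm P_\lambda)$ holds.
\end{thm}

\subsection{Proof of Theorem \ref{thm:gap}}
Let $\kappa$ be the supremum of the shifts for which the property holds. By Proposition \ref{prop:start} and Lemma \ref{lem:reduce}(2), it suffices to rule out $-\infty<\kappa<\lambda$. We assume this inequality, and note that $(\mathrm P_\kappa)$ holds.

Consider a rational axis-parallel rectangle $H$, a direction, and a rational $\sigma>0$. Let $H'$ be obtained from $H$ by adding $\sigma$ at both ends in this direction and removing $\sigma$ on both sides. We require both rectangles to be in the interior of $\Lambda$. A \emph{shortcut} is the event that, in the given direction, $\{f\ge1+\kappa\}$ crosses $H'$ but no $1$-path crosses $H$. Enumerate these events as $E_1,E_2,\dots$. One of the following alternatives holds.
\begin{itemize}
\item[(A)] For some $k$, we have $\max_{j\le k}\P(E_j)\ge1/k$ whenever $\eps\le1/k$ and $\eps N\ge k$.
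\item[(B)] Along some sequence with $\eps\to0$ and $\eps N\to\infty$, we have $\P(E_j)\to0$ for every $j$.
\end{itemize}
Parts (1) and (2) below exclude (A), and Part (3) excludes (B).

\subsubsection*{\textbf{Part (1): planting shortcuts}}
We modify the field in a box so that the mollified field connects all the paths entering the box, while the field itself gains no connection.

\begin{claim}\label{claim:plant}
Assume (A). There are $\theta>0$ and $L'<\infty$ such that the following holds when $\eps/\delta$ is small and $\eps N$ is large. There are a set $\G$ satisfying \eqref{eq:good} and a Markov kernel $\mathcal T$, which maps $\psi\in\G$ to a random field $\psi'$ on $Q$ that equals $\psi$ near $\partial Q$, such that:
\begin{enumerate}
\item[(i)] Two points of $\partial Q$ that are joined in $Q$ by a $1$-path of $\psi'$ are joined in $Q$ by a $1$-path of $\psi$.
\item[(ii)] We have $\psi'\ge\psi$ outside the interior of $\Lambda_{2\delta}$. Call a $1$-path of $\psi$ from $\partial Q$, stopped on hitting $\Lambda_{2\delta}$, an \emph{arm}. The endpoint of each arm is surrounded by a continuum in $\{f(\psi')\ge1+\kappa\}$ that stays at distance between $\theta\delta/2$ and $3\theta\delta$ from it. All these continua are connected in $\{f(\psi')\ge1+\kappa\}\cap\Lambda_{5\delta/2}$.
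\item[(iii)] If $P$ is the law of the GFF in $Q$ with any boundary values, then $(\1_\G P)\mathcal T\le L'P$.
\end{enumerate}
\end{claim}

\begin{proof}
Rescale so that $\delta=1$. We first describe the modification, and show that it works with probability as close to $1$ as we wish for $\psi=\phi^U$. The parameters are chosen in the order in which they appear.

By Lemma \ref{lem:basic}(3), we can choose $r>0$ and then $\theta<r/100$ so that the following is likely. Two $1$-paths of $\psi$ that pass close to each other in $\Lambda_{5/2}$ are connected in $Q$, in either of two cases:
\begin{itemize}
\item they have diameter at least $1/2$ and come within $3r$ of each other;
\item they have diameter at least $r$ and come within $100\theta$ of each other.
\end{itemize}
Divide $\partial\Lambda_2$ into segments of length $\theta$, with midpoints $m_j$. Let $J$ be the set of segments that contain the endpoint of an arm. If $J$ is empty, set $\psi'=\psi$.

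\smallskip
\textit{The skeleton.} For each $j\in J$, place a small box $W_j$ at the middle of the segment from $m_j$ to the origin, these boxes being disjoint. By (A), one of $k$ given shortcuts has probability at least $1/k$ for $\phi^{W_j}$. Let $H_j$ and $H_j'$ be its rectangles. By the two \emph{ends} of $H_j'$ we mean its parts at distance at least $\sigma/2$ from $H_j$, with $\sigma$ rescaled to $W_j$.

Join $m_j$ to one end, and the other end to the origin, by two disjoint polygonal arcs that avoid $H_j$ and are radial outside $W_j$. Let $\Sigma^+$ be the union over $j\in J$ of these arcs, the ends, and the \emph{caps} $\Lambda_{2\theta}(m_j)$. Let $\Sigma=\Sigma^+\cup\bigcup_jH_j'$. There are finitely many possible pictures. Fix $\sigma'>0$ much smaller than all the lengths and gaps in them.

Choose smooth functions $\chi^\pm$ with values in $[0,1]$ as follows. The function $\chi^+$ is $1$ within $\sigma'/8$ of $\Sigma^+$ and vanishes beyond distance $\sigma'/4$. The function $\chi^-$ is $1$ at the points of $\Lambda_{2-5\theta}$ at distance at least $\sigma'/2$ from $\Sigma$. It vanishes outside $\Lambda_{2-4\theta}$ and within $\sigma'/3$ of $\Sigma$.

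\smallskip
\textit{The modification.} Resample the field in each $W_j$, given the field outside, conditioned on the shortcut. Call the result $\psi^\circ$. Then set
\[\psi'=\psi^\circ+g,\qquad g=M(\chi^+-\chi^-).\]
By \eqref{eq:CM}, for a small $p_1>0$, it is likely that all the conditioning events have conditional probability at least $p_1$. We abort otherwise. For given $J$, the law of $\psi^\circ$ on this event is at most $p_1^{-|J|}$ times that of $\psi$. So by Lemmas \ref{lem:basic}(1) and \ref{lem:wall}, for large $M$ it is likely that:
\begin{itemize}
\item $\psi^\circ$ has no $M$-path of diameter $\sigma'/2$ in $\Lambda_2$;
\item $\{f(\psi^\circ)\ge1+\kappa-M\}$ crosses, in both directions, each rectangle of any prescribed finite family.
\end{itemize}
We also abort if $|(\psi',g)_\nabla|$ exceeds a large constant, which is unlikely.

\smallskip
\textit{Property (ii).} The first assertion is clear. Near $\Sigma^+$ we have $f(\psi')=f(\psi^\circ)+M$. Choose the family of rectangles so that their crossings surround $\Lambda_\theta(m_j)$ inside each cap, follow the arcs, and cross each end from side to side. On $H_j'$ we have $f(\psi')\ge f(\psi^\circ)$, so the shortcut connects the crossings of its two ends. All caps are therefore connected through the origin.

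\smallskip
\textit{Property (i).} Let $\pi$ be a $1$-path of $\psi'$ between two points of $\partial Q$, and let $Z_j=\Lambda_{10\theta}(m_j)$. Inside $\Lambda_{2-6\theta}$, the path $\pi$ stays within $\sigma'$ of $\Sigma$. It cannot cross any $H_j$, because $\psi'\le\psi^\circ$ there. So each visit of $\pi$ to $\Lambda_{2-6\theta}$ begins and ends in the same $Z_j$. Outside $\Lambda_{2-6\theta}$ and the boxes $Z_j$, we have $\psi'\le\psi$.

Thus either $\pi$ is a $1$-path of $\psi$, or we can extract from it a finite sequence of $1$-paths of $\psi$, possibly reduced to points, such that each one ends in a box $Z_j$ in which the next one starts. The first and last of them reach $\partial Q$. Each $Z_j$ contains the endpoint of an arm. A piece of diameter at least $r$ is connected to the arms of the boxes that it meets. If a piece is shorter, the arms at its two extremities come within $3r$ of each other, so they are connected. This proves (i).

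\smallskip
\textit{Definition of $\G$.} Call the modification successful if it is not aborted and (i) and (ii) hold. Let $\G$ be the set of $\psi$ for which success has probability at least $1/2$, and let $\mathcal T$ be the modification conditioned on success. The resampling multiplies densities by at most $p_1^{-|J|}$. The shift multiplies them by $\exp((\psi',g)_\nabla-\|g\|^2/2)$, which is bounded on success. Neither bound depends on the boundary values, and summing over $J$ gives (iii).

It remains to check \eqref{eq:good}. By Lemma \ref{lem:basic}(1), there is $a_0$ with the following property. For $a\ge a_0$ the origin is shielded with probability at least $1-q_*$, and for $a\le-a_0$ there is no arm with probability at least $1-q_*$. In the latter case the modification is trivially successful. For $|a|\le a_0$, absolute continuity reduces \eqref{eq:good} to making $\P(\phi^U\notin\G)$ small enough, which we have just done.
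\end{proof}

\subsubsection*{\textbf{Part (2): shortcuts improve the shift}}
Assume (A). Let $p=\min(p_*,1/(2L'))$ and $s=mp$. We let $\delta\to0$ so slowly that Claim \ref{claim:plant} applies and that $(\mathrm P_\kappa)$ holds w.h.p.\ with $c=1$ and $\tau=\theta\delta/10$.

We couple two GFFs $\phi$ and $\phi_0$ that agree outside the candidate boxes $Q_i$. Condition on the marks and on the field outside these boxes. In each box, let $P$ be the conditional law of the field, and consider the measure
\[\Pi(d\psi,d\psi')=p\,\alpha(\psi)P(d\psi)\mathcal T(\psi,d\psi').\]
Both its marginals are at most $P/2$. Independently in each box, we use three kinds of outcome:
\begin{itemize}
\item with mass $\Pi$, set $(\phi_0,\phi)=(\psi,\psi')$ and raise the site;
\item with mass $\Pi$, set $(\phi_0,\phi)=(\psi',\psi)$ and do not raise it;
\item with the remaining mass, set $\phi_0=\phi$ and do not raise it.
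\end{itemize}
In the last case, the common value is distributed according to $P$ minus the two marginals of $\Pi$. Then both fields are GFFs, and given $\phi_0$ each candidate is raised independently with probability $p\alpha_i(\phi_0)$. We are in the setting of Section \ref{s:sprinkle}.

The set $A$ contains every candidate box that it meets. It is therefore optional for $\phi$ as well, with the same function $h_A$. Fix a box $T$ disjoint from $S$, and a small $\tau>0$. By Proposition \ref{prop:sprinkle} and Lemma \ref{lem:trap}, the following holds w.h.p. If a $(1-s/2)$-path of $\phi$ joins $S$ to $T$, then a $1$-path $\pi$ of $\hat\phi$ joins $S$ to the $\tau$-neighbourhood of $T$, and stays at distance $10\delta$ from $\partial\Lambda$. We trim $\pi$ so that it starts and ends outside the interiors of the candidate boxes.

In boxes of the second kind, use (i) to replace the passages of $\pi$ by $1$-paths of $\phi$. In a raised box, a passage that avoids $\Lambda_{2\delta}(x_i)$ is a $1$-path of $\phi$, by (ii). Any other passage begins and ends with an arm, and arms are also $1$-paths of $\phi$. We obtain a sequence of $1$-paths of $\phi$ such that each one ends with an arm of a raised box, and the next one starts with an arm of the same box.

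Discard the pieces that start and end in the same box, as well as the first and last pieces if their endpoints are less than $\delta$ apart. By $(\mathrm P_\kappa)$, each remaining piece is $\theta\delta/10$-followed by a continuum in $\{f\ge1+\kappa\}$. By (ii), consecutive continua are connected in this set. So $\{f\ge1+\kappa\}$ contains a continuum that comes within $2\tau$ of both $S$ and $T$.

By Lemma \ref{lem:reduce}(1), property $(\mathrm P_{\kappa+s/2})$ holds. This contradicts the definition of $\kappa$.

\subsubsection*{\textbf{Part (3): no shortcuts}}
Assume (B), and work along the corresponding sequence. By absolute continuity and symmetry, shortcuts also have vanishing probability at all other levels, and for $-\phi$. Choose $t$ with $\max(0,2\kappa)<t<2\lambda$. For rational $0<\eta\ll\eta_0\ll1$, consider the rectangle
\[[-\tfrac12,\tfrac12]\times[-1+\eta,-1+\eta_0].\]
By planar duality, it is crossed either vertically by $\{f\ge t/2\}$ or horizontally by $\{f\le t/2\}$.

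In the first case there is w.h.p.\ a $(t/2-\kappa)$-path from height $-1+2\eta$ to height $-1+\eta_0/2$. As $t/2-\kappa>0$, this is unlikely for small $\eta$, by Lemma \ref{lem:basic}(2). In the second case, since $t/2+\kappa<t$, w.h.p.\ a path $\pi$ in $\{\phi\le t\}$ crosses horizontally the strip
\[[-\tfrac14,\tfrac14]\times[-1+\eta/2,-1+2\eta_0].\]
So for every $\eta_0$ and all small enough $\eta$, such a path exists with limiting probability at least $3/4$.

Pass to a subsequence along which $(\phi,\pi)$ converges in law to $(\Gamma,\pi_\infty)$. By (e), some component $O$ of $\Lambda\setminus\V_t$ is a Jordan domain that touches the bottom side between the abscissas $\pm1/8$, and whose boundary contains no segment of that side. Choose $\eta_0$ small. Then with probability at least $3/4$, and for all $\eta$, the set $O$ contains a vertical crossing of the strip but no horizontal one.

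Thus, with probability at least $1/2$, the continuum $\pi_\infty$ meets both $O$ and $\V_t$. Let $A$ be the metric graph version of $\V_t$, which converges to it by (d). Off $A$, the field $\phi-t$ is a zero boundary GFF. The path $\pi$ then contains a piece on which this field is negative, going from a macroscopic distance from $A$ to a vanishing distance. This contradicts Lemma \ref{lem:basic}(2), and the theorem is proved.\qed

\section{Convergence of the contour lines}\label{s:conv}

Let $D$ be a Jordan domain with smooth boundary, and let $D_\eta$ be the set of points of $D$ at distance more than $\eta$ from $\partial D$. Let $\Gamma$ be a GFF in $D$ with piecewise constant boundary values, and let $\Gamma_\eps=\Gamma*\rho_\eps$. By Sard's theorem and absolute continuity, a fixed level is a.s.\ a regular value of $\Gamma_\eps$ in $D_\eta$ for $2\eps<\eta$. Its contours there are disjoint smooth curves.

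\subsection{Following curves in the continuum}
Theorem \ref{thm:gap} follows one path at a time. We first show that the continua it provides can be joined together.

\begin{prop}\label{prop:cont}
Fix $c\in\R$ and $\tau>0$. Let $F$ be the first passage set $\Aa_c$ or, for zero boundary values and $c=0$, the union of the positive excursion clusters of diameter at least $\tau$. There is $\theta>0$ such that, for all small $\eps$, the following holds with probability at least $1-\tau$. To each $x\in F\cap D_\tau$ one can assign a point $x'$ with $|x-x'|\le\tau$, in such a way that if $|x-y|\le\theta$, then $x'$ and $y'$ are joined in $\{\Gamma_\eps>c+\lambda\}$ by a path of diameter at most $\tau$.
\end{prop}

\begin{proof}
A \emph{frame} of radius $r$ around $x$ consists of lengthwise crossings, by $c$-paths, of the rectangle $x+[-3r,3r]\times[r,2r]$ and of its three rotations about $x$. We claim that for any $\tau_1,\theta>0$ the following is likely, for small $r_0$ and large $N$. Every point of $\Lambda_{1-\tau_1}$ on a $c$-path of diameter $\tau_1$ is within $\theta/10$ of a vertex that lies on a $c$-path of diameter $\tau_1/2$ and has a frame of radius in $[r_0,\theta/100]$.

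By absolute continuity, we may take $c=0$. Let $\mathcal U$ be the set of vertices of $\Lambda_{1-\tau_1/2}$ whose own sign cluster does not contain four such crossings, for any radius in this range. By Dynkin's isomorphism,
\[\E\sum_k\nu_k^N(\Lambda)\nu_k^N(\mathcal U)=N^{-4}\sum_{x,y}\E[\phi(x)\phi(y)\1_{x\in\mathcal U}]\le N^{-4}\sum_{x,y}G(x,y)\,q(x,y).\]
Here $x$ ranges over $\Lambda_{1-\tau_1/2}$, and $q(x,y)$ is the probability that the path from $x$ to $y$ makes no frame around $x$ with radius in $[r_0,\theta/100]$. A planar random walk has a chance bounded below to make a frame at each scale, so the right side tends to $0$ with $r_0$. Since $\nu_k^N\to\nu_k$ and $\nu_k$ has support $C_k$, the claim follows.

By scaling and absolute continuity, this claim, Lemma \ref{lem:basic}(3) and Theorem \ref{thm:gap} all hold on compact subsets of $D$. Couple the metric graph GFFs in $D$ so that they converge to $\Gamma$. Let $\tau_1=\tau/100$, and choose $\theta\ll\tau_1$ so that it is likely that points within $10\theta$ of each other, on $c$-paths of diameter $\tau_1/2$, are joined by a $c$-path of diameter at most $2\tau_1$.

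Take a maximal $\theta$-separated set among the points of $D_{\tau/2}$ that lie on $c$-paths of diameter $\tau_1$. Near each of its points, choose a framed vertex as in the claim. The frames lie outside one another. Framed vertices within $10\theta$ of each other are joined by $c$-paths of diameter at most $2\tau_1$.

Now follow all these paths, and all crossings in the frames, with precision $r_0/10$. By Theorem \ref{thm:gap} and Lemma \ref{lem:reduce}(2), it is likely that this can be done in $\{f\ge c+\lambda+\eta\}$, for a small $\eta>0$. Each frame gives a continuum surrounding its vertex. Two of these are connected whenever their vertices are within $10\theta$.

For each $\eps$, take $N$ so large that it is likely that $|f-\Gamma_\eps|<\eta$ on $D_{\tau/4}$. By (c) and (d), we can also ensure that every $x\in F\cap D_\tau$ is within $\theta$ of a $c$-path of diameter $\tau_1$. Let $x'$ be a point of the continuum around the framed vertex nearest to $x$. The set $\{\Gamma_\eps>c+\lambda\}$ is open, so the connecting continua can be replaced by paths.
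\end{proof}

In particular, a curve in $F\cap D$ is uniformly approximated by curves in $\{\Gamma_\eps>c+\lambda\}$. Closed curves are approximated by closed curves, and curves that meet are approximated by curves that meet. By symmetry, the same holds for $\V_t$ and $\{\Gamma_\eps<t-\lambda\}$.

\subsection{The chordal contour}
Let $a,b\in\partial D$ be distinct, and give $\Gamma$ the boundary values $\lambda$ and $-\lambda$ on the two arcs between them. Let $\gamma$ be its level line from $a$ to $b$. This is an SLE$_4$ curve determined by $\Gamma$, and given $\gamma$ the field on its two sides is a GFF with constant boundary values $\lambda$ and $-\lambda$ respectively \cite{SS2}. A \emph{zero crossing} is an arc of $\{\Gamma_\eps=0\}\cap\overline{D_\eta}$ that joins $\Lambda_r(a)$ to $\Lambda_r(b)$ and otherwise avoids these two boxes.

\begin{thm}\label{thm:sle}
Let $\tau>0$. With probability tending to $1$ as first $\eps\to0$, then $\eta\to0$ and then $r\to0$, there is a zero crossing, and every zero crossing is within Hausdorff distance $\tau$ of $\gamma$.
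\end{thm}

\begin{proof}
By uniqueness, $\Aa_{-\lambda}$ can be constructed by first exploring $\gamma$ and then, on its positive side, the first passage set of depth $2\lambda$. So it contains $\gamma$. By (e), it also contains a path from an interior point of $\gamma$ to an interior point of the positive arc, which avoids $a$ and $b$.

Apply Proposition \ref{prop:cont} with precision much smaller than $\eta$. We obtain a curve $\gamma^+\subseteq\{\Gamma_\eps>0\}$ that approximates $\gamma$ between $\Lambda_{r/2}(a)$ and $\Lambda_{r/2}(b)$. We also obtain a tail in $\{\Gamma_\eps>0\}$ that goes from $\gamma^+$ to a point outside $\overline{D_\eta}$ near the positive arc, and avoids both boxes. Similarly, we obtain $\gamma^-$ and its tail in $\{\Gamma_\eps<0\}$.

If there were no zero crossing, some connected subset of $\{\Gamma_\eps\ne0\}$ would separate the two boxes in $\overline{D_\eta}$. It would meet both $\gamma^+$ and $\gamma^-$, which is impossible.

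Now suppose that a zero crossing contains a point $w$ at distance at least $\tau'$ from $\gamma$, say on the positive side. Form a closed curve that starts on the positive arc, follows the tail, follows $\gamma^+$ towards $a$, goes to $a$ inside $\Lambda_{r/2}(a)$, and returns along the positive arc. Form another one with $b$ in place of $a$. In their difference the tail cancels, and what remains winds once around $w$ if $r$ is small. So one of the two curves, say the first, has non-zero winding number around $w$. It avoids $\Lambda_r(b)$, and has winding number zero there. The part of the crossing from $w$ to $\Lambda_r(b)$ must therefore meet this curve. But the curve lies in the union of $\{\Gamma_\eps>0\}$, the complement of $\overline{D_\eta}$, and the interior of $\Lambda_r(a)$. This is a contradiction.

Hence every zero crossing lies within $\tau'$ of $\gamma$. It is connected and joins the two boxes, and $\gamma$ is a simple curve. Taking $\tau'$ small gives the bound on the Hausdorff distance.
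\end{proof}

\subsection{The contour loops}
Now let $\Gamma$ have zero boundary values. For $z\in D$, let $\ell(z)$ be the loop of $\Aa_{-2\lambda,2\lambda}$ that surrounds $z$. Its label is $2\lambda$ or $-2\lambda$. Let $\ell_{\eps,\eta}(z)$ be the outermost closed curve of $\{|\Gamma_\eps|=\lambda\}$ that is contained in $D_\eta$ and surrounds $z$.

\begin{thm}\label{thm:cle}
Let $z\in D$ and $\tau>0$. With probability tending to $1$ as first $\eps\to0$ and then $\eta\to0$, the curve $\ell_{\eps,\eta}(z)$ exists and is within Hausdorff distance $\tau$ of $\ell(z)$, and the sign of $\Gamma_\eps$ on it is the sign of the label of $\ell(z)$.
\end{thm}

\begin{proof}
Write $\ell=\ell(z)$. By symmetry, assume that its label is $2\lambda$, and take $\eta$ so small that $\ell\subseteq D_{2\eta}$. The loop $\ell$ is the outer boundary of a positive cluster $C$, which is the first passage set of depth $2\lambda$ inside $\ell$ \cite{ALS3}. In particular, $C\subseteq\Aa_{-2\lambda}$. The carpet $\Aa_{-2\lambda,2\lambda}$ contains $\ell$, is connected to $\partial D$, and lies in both $\V_{2\lambda}$ and $\Aa_{-2\lambda}$. Proposition \ref{prop:cont}, with a precision $\tau'\ll\eta$, therefore gives:
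\begin{itemize}
\item a closed curve $\gamma^+\subseteq\{\Gamma_\eps>\lambda\}$ that is uniformly close to $\ell$;
\item a closed curve $\gamma^-\subseteq\{\Gamma_\eps<\lambda\}$ that is uniformly close to $\ell$, and is joined in $\{\Gamma_\eps<\lambda\}$ to the complement of $D_\eta$;
\item a path in $\{\Gamma_\eps>-\lambda\}$ from the complement of $D_\eta$ to a point $w$ inside $\ell$, whose distance to $\ell$ stays bounded below as $\tau'\to0$.
\end{itemize}

Both closed curves wind once around all points inside $\ell$ that are not close to $\ell$. As $\gamma^-$ is joined to the complement of $D_\eta$, it lies outside $\gamma^+$, and outside every contour at height $\lambda$ in $D_\eta$. The outer boundary of the component of $\{\Gamma_\eps>\lambda\}$ containing $\gamma^+$ is such a contour, and it surrounds $z$. So the outermost one surrounding $z$, call it $J$, lies between $\gamma^+$ and $\gamma^-$. It stays close to $\ell$ and separates the inner points from the outer ones. Since $\ell$ is a Jordan curve, the Hausdorff distance between $J$ and $\ell$ tends to $0$ with $\tau'$.

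Finally, a contour at height $-\lambda$ in $D_\eta$ cannot surround $w$, whereas $J$ does. Such a contour therefore does not surround $J$, and $J=\ell_{\eps,\eta}(z)$.
\end{proof}

Every loop of $\Aa_{-2\lambda,2\lambda}$ surrounds a rational point, so Theorem \ref{thm:cle} recovers the whole labelled CLE$_4$ from the contours of $\Gamma_\eps$.

\end{document}
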